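# The optimal rate of convergence in asymptotic freeness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be any self-adjoint polynomial in independent GUE matrices, Haar unitaries and deterministic matrices of size $N$. We prove that, at every energy, the eigenvalue counting function of $X$ differs from its free-probability prediction by a sub-Gaussian error of size $\sqrt{\log N}$. The constants depend only on the degree and the number of variables. This gives the sharp convergence rates $\log N/N$ in Kolmogorov distance and $\sqrt{\log N}/N$ in Wasserstein distance. The same rates hold for unitary Brownian motion, uniformly in time, and for polynomials in several such motions. For arbitrary polynomials in Wigner matrices we obtain the Kolmogorov rate $N^{-1+\varepsilon}$. No stability or regularity assumption is made.

## 1. Results

Meckes and Melcher [MeM] proved that the spectral measure of Brownian motion on $\mathrm U(N)$ converges to Biane's measure $\nu_t$ at rate $N^{-2/5}\log N$ in the Wasserstein distance $W_1$. Their problem is an instance of a general one. By Voiculescu's theorem [Vo], free probability predicts the spectrum of a polynomial in independent random matrices. How accurate is the prediction?

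Let $(\mathcal A,\tau)$ be a tracial von Neumann algebra containing the matrix algebra $\mathrm M_N$, standard semicircular elements $s_j$ and Haar unitaries $u_j$, all free from one another. Write $\mu_T$ for the spectral distribution of $T$, and put
$$n_T(E)=N\mu_T((-\infty,E]).$$
The Kolmogorov distance $d_K$ is the largest discrepancy over half-lines, or over arcs for measures on the circle. Throughout, $N\ge2$, and $P$ is a self-adjoint noncommutative $*$-polynomial of degree at most $k$ in at most $k$ variables.

**Theorem 1.** *Let $H_j$ be GUE matrices and $U_j$ Haar unitaries, all independent, and let $B_j\in \mathrm M_N$ be arbitrary. Put $X=P(H,U,B)$ and $x=P(s,u,B)$. For all $E\in\mathbb R$ and $r,D>0$,*
$$\mathbb P\big(|n_X(E)-n_x(E)|>r\big)\le Ce^{-cr^2/\log N},\tag{1}$$
$$\mathbb P\Big(d_K(\mu_X,\mu_x)>C_D\frac{\log N}{N}\Big)\le N^{-D}.\tag{2}$$
*Here $C,c>0$ depend only on $k$, and $C_D$ only on $k$ and $D$. If the coefficients of $P$ and the norms of the $B_j$ are bounded by $K$, then also*
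$$\mathbb E\,W_1(\mu_X,\mu_x)\le C_{k,K}\frac{\sqrt{\log N}}{N}.\tag{3}$$

All three orders are sharp, already for a single GUE matrix [Gus, CFLW].

**Theorem 2.** *(a) Let $\mu_t^N$ be the spectral measure of Brownian motion on $\mathrm U(N)$, normalized as in [MeM]. There are absolute constants $C,c>0$ such that, for all $t,r>0$ and all arcs $I$,*
$$\mathbb P\big(N|\mu^N_t(I)-\nu_t(I)|>r\big)\le Ce^{-cr^2/\log N}.$$
*The bounds (2) and (3) hold for $(\mu_t^N,\nu_t)$ with constants independent of $t$. With probability at least $1-N^{-D}$,*
$$\sup_{t\le T}W_1(\mu_t^N,\nu_t)\le C_{T,D}\frac{\sqrt{\log N}}N.$$

*(b) The bounds (2) and (3) of Theorem 1 remain true if some of the $U_j$ are independent unitary Brownian motions at arbitrary times $t_j$, and the corresponding $u_j$ have laws $\nu_{t_j}$. The bound (2) also holds on the circle for any word in the $U_j,U_j^*$.*

The last statement covers the holonomy of the planar $\mathrm U(N)$ Yang–Mills field along any piecewise affine loop, since this holonomy is such a word [Lé].

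A *Wigner matrix* is a Hermitian matrix with independent centered entries on and above the diagonal, with $\mathbb E|\sqrt Nw_{ab}|^p\le C_p$ for all $p$, and $\mathbb E|w_{ab}|^2=1/N$ for $a\ne b$. We require that it either be real or satisfy $\mathbb Ew_{ab}^2=0$ for $a\neq b$.

**Theorem 3.** *Let $W_j$ be independent Wigner matrices, $X=P(W)$ and $x=P(s)$. For all $\varepsilon,D>0$ and $N\ge N_0(\varepsilon,D,k,(C_p))$,*
$$\mathbb P\big(d_K(\mu_X,\mu_x)>N^{-1+\varepsilon}\big)\le N^{-D}.$$

The Stieltjes transforms of two measures differ at $z$ by at most $\pi d_K/\operatorname{Im}z$. So (2) and Theorem 3 contain the optimal averaged local law on the whole real line, including edges, cusps and points of infinite density. They also give rigidity: under (2), the $i$-th eigenvalue lies between the quantiles of $\mu_x$ of orders $(i\pm C\log N)/N$.

### Previous results

- **Unitary Brownian motion.** Adhikari and Landon [AL] improved [MeM] to an error $N^{\varepsilon}$ for the number of eigenvalues in an arc, for $N^{-C}\le t\le T$.
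- **The sum $A+UBU^*$.** For general $A,B$, concentration about the mean was known at rate $N^{-1/2}$ for the distribution function [Ka] and $N^{-2/3}$ in $W_1$ [MM1]. Bao, Erdős and Schnelli obtained the rate $N^{-1+\varepsilon}$ in the regular bulk and at regular edges [BES1, BES2].
- **General polynomials.** For GUE matrices, Banna and Mai [BM] obtained a Kolmogorov rate given by a small, degree-dependent power of $N$. For Wigner matrices, Erdős, Krüger and Nemish [EKN] proved the bulk local law assuming boundedness and stability for the matrix Dyson equation. Guionnet, Huang and Wang [GHW] establish stability at all but finitely many bulk energies, on their way to bulk universality. Edges of quadratic polynomials are treated in [FKN].
- **One random matrix.** A local law for a Wigner matrix with an arbitrary additive deformation, with an $N^\varepsilon$ loss, is proved in [CEH]; see also [HL]. The sharp order $\log N$ was known for classical one-matrix ensembles [MM2, CFLW, BLZ].

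What is new here is the treatment of every polynomial at every energy, with constants independent of the coefficients. Theorems 1 and 2 also allow unitary and arbitrary deterministic arguments, and replace $N^\varepsilon$ by the correct logarithm. We do not address eigenvectors or the outermost $O(\log N)$ eigenvalues, and Theorem 3 retains the factor $N^\varepsilon$.

### Method

We follow a matrix-valued spectral parameter along a random characteristic, an idea used in the scalar case by von Soosten and Warzel [SW]; see also [HL, AL]. Three observations replace the usual stability analysis.

1. A suitably smoothed counting function is an exact martingale along the characteristic.
2. A variational problem, reminiscent of operator scaling [Gur], selects a smoothing scale in all matrix directions at once.
3. At that scale, every relevant quadratic variation is bounded by the decrease of one log-determinant, which is automatically $O(\log N)$.

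## 2. Gaussian pencils

On $\mathrm M_d\otimes\mathcal A$ put $\langle\cdot\rangle=\mathrm{id}\otimes\tau$ and $\operatorname{Tr}=N\operatorname{Tr}_d\langle\cdot\rangle$. This extends the usual trace on $\mathrm M_d\otimes \mathrm M_N$. We identify $b\in \mathrm M_d$ with $b\otimes1$, and put $n_T(E)=\operatorname{Tr}1_{(-\infty,E]}(T)$.

By the min–max principle, $n_T(E)$ decreases as $T$ increases, and $n_T(0)$ is invariant under invertible congruences $T\mapsto aTa^*$. A perturbation of rank $\varrho$ changes the counting function of a matrix by at most $\varrho$.

A *pencil* and its free counterpart are
$$X=A_0+\sum_jA_j\otimes H_j,\qquad x=A_0+\sum_jA_j\otimes s_j,$$
where $A_0\in \mathrm M_d\otimes \mathrm M_N$ and the finitely many $A_j\in \mathrm M_d$ are Hermitian.

**Theorem 4.** *Every pencil satisfies (1), with constants depending only on $d$. If some of the $H_j$ are GOE matrices, then (1) holds for $r\ge C\log N$.*

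### 2.1 A smoothed counting function

Let $T\in \mathrm M_d\otimes\mathcal A$ be self-adjoint, and let $Z\in \mathrm M_d$ have $Y=\operatorname{Im}Z>0$. Using the principal logarithm, define
$$g=\langle(T-Z)^{-1}\rangle,\qquad \Lambda(T,Z)=-\operatorname{Im}\operatorname{Tr}\log(T-Z)-N\operatorname{Tr}_d(Y\operatorname{Re}g).$$

**Lemma 5.** *We have $0\le\operatorname{Im}g\le Y^{-1}$. If $-Y\le \operatorname{Re}Z-E\le Y$, then*
$$|\Lambda(T,Z)-\pi n_T(E)|\le CN\operatorname{Tr}_d(Y\operatorname{Im}g).$$

*Proof.* Put $\xi=Y^{-1/2}(T-\operatorname{Re}Z)Y^{-1/2}$. Then $Y^{1/2}gY^{1/2}=\langle(\xi-i)^{-1}\rangle$. This gives the first claim, and also
$$N\operatorname{Tr}_d(Y\operatorname{Im}g)=\operatorname{Tr}(1+\xi^2)^{-1}.$$
Differentiating along the path $Y^{t/2}(\xi-i)Y^{t/2}$ gives
$$\operatorname{Tr}\log(T-Z)=N\log\det Y+\operatorname{Tr}\log(\xi-i).\tag{4}$$
Hence
$$\Lambda(T,Z)=\operatorname{Tr}h(\xi),\qquad h(u)=\operatorname{arccot}u-\frac u{1+u^2}=\int_u^\infty\frac{2\,\mathrm dv}{(1+v^2)^2}.\tag{5}$$
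For $|a|\le1$ we have
$$|h(u)-\pi1_{u\le a}|\le \frac{C}{1+u^2}.\tag{6}$$
Finally, $T-E$ is congruent to $\xi+b$ for some $b$ with $\|b\|\le1$. So $n_\xi(-1)\le n_T(E)\le n_\xi(1)$, and (6) completes the proof. ∎

### 2.2 The free model

The map $\mathcal S[b]=\sum_jA_jbA_j$ preserves positivity and is symmetric for the pairing $\operatorname{Tr}_d(ab)$. The function $M=M(Z)=\langle(x-Z)^{-1}\rangle$ satisfies the operator-valued subordination equation (see [Ma, §4])
$$M=\langle(A_0-Z-\mathcal S[M])^{-1}\rangle,\qquad \operatorname{Im}Z>0.\tag{7}$$
It follows that
$$\operatorname{Tr}\log(x-Z)=\operatorname{Tr}\log(A_0-Z-\mathcal S[M])+\tfrac N2\operatorname{Tr}_d(M\mathcal S[M]).$$
Indeed, both sides have differential $-N\operatorname{Tr}_d(M\,\mathrm dZ)$, and their difference tends to zero as $Z=iy\to i\infty$. Taking imaginary parts gives the conservation law
$$\Lambda(x,Z)=\Lambda(A_0,Z+\mathcal S[M]).\tag{8}$$

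**Lemma 6 (balanced scale).** *Let $0<\delta\le1/4$. For almost every $E\in\mathbb R$ there is $Y>0$ such that*
$$\delta Y^{-1}\le\operatorname{Im}M(E+iY)\le2\delta Y^{-1}.$$

*Proof.* By Fubini's theorem, $\ell_0=N^{-1}\operatorname{Tr}\log|x-E|$ is finite for almost every $E$. Fix such an $E$, and put
$$\ell(Y)=N^{-1}\operatorname{Re}\operatorname{Tr}\log(x-E-iY).$$
The gradient of $\ell$ is $\operatorname{Im}M(E+iY)\ge0$. Comparing $Y$ with a small multiple of the identity gives $\ell(Y)\ge\ell_0$. By (4), also $\ell(Y)\ge\log\det Y$.

Consider
$$\Psi(Y)=\ell(Y)-\delta\log\det Y+\delta\log\operatorname{Tr}_dY^{-1}.$$
The two lower bounds on $\ell$, together with $\operatorname{Tr}_dY^{-1}\ge(\det Y)^{-1/d}$, give
$$\Psi(Y)\ge(1-\delta)\ell_0+\delta\log\operatorname{Tr}_dY^{-1},\qquad \Psi(Y)\ge(1-\delta-\delta/d)\log\det Y.$$
Thus the sublevel sets of $\Psi$ are compact subsets of $\{Y>0\}$. At a minimizer,
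$$\operatorname{Im}M(E+iY)=\delta Y^{-1}+\delta\frac{Y^{-2}}{\operatorname{Tr}_dY^{-1}}.$$
The last term lies between $0$ and $\delta Y^{-1}$. ∎

By right-continuity of counting functions and Fatou's lemma, it suffices to prove uniform tail bounds at these energies. Replace $X$ by the pencil $Y^{-1/2}(X-E)Y^{-1/2}$, and do the same for $x$. We may then assume
$$E=0,\qquad \delta\le\operatorname{Im}M\le2\delta,\qquad\text{where from now on }M=M(i).\tag{9}$$
Put $Z_0=i+\mathcal S[M]$ and $Y_0=\operatorname{Im}Z_0$. By (7) and Lemma 5, $\operatorname{Im}M\le Y_0^{-1}$. Therefore
$$1+\delta\mathcal S[1]\le Y_0\le\delta^{-1}.\tag{10}$$
This upper bound is the reason no norms enter our constants.

### 2.3 Proof of Theorem 4

Assume (9) with $1/N\le\delta\le1/4$. We will show that
$$\mathbb P\big(|n_X(0)-n_x(0)|>C_1N\delta\big)\le Ce^{-c(N\delta)^2/\log N}\tag{11}$$
for some $C_1\ge4d$. The theorem follows by taking $\delta=r/(C_1N)$, since the cases $r\le C_1$ and $r\ge dN$ are trivial. First suppose that all $H_j$ are GUE.

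**Step 1: three martingales.** Let $H_j(t)$ be independent Hermitian Brownian motions with $H_j(1)=H_j$, and let $X_t$ be the corresponding pencil. The Itô rule is $\mathrm dX\,B\,\mathrm dX=\mathcal S[\langle B\rangle]\,\mathrm dt$. Starting from $Z_0$, solve the random differential equation
$$\dot Z_t=-\mathcal S[g_t],\qquad g_t=\langle G_t\rangle,\qquad G_t=(X_t-Z_t)^{-1}.$$
Put $Y_t=\operatorname{Im}Z_t$ and $\Lambda_t=\Lambda(X_t,Z_t)$, and define the predicted endpoint
$$\widehat Z_t=Z_t-(1-t)\mathcal S[g_t].$$
By (7) and (8), $g_0=M$, $\widehat Z_0=i$ and $\Lambda_0=\Lambda(x,i)$.

Let $\sigma$ be the first time that $\|g_t-M\|=\delta/2$, or $\|\widehat Z_t-i\|=1/2$, or $t=1$. Until then $Z_t$ is bounded and
$$Y_t\ge\tfrac12\big(1+(1-t)\delta\mathcal S[1]\big),\tag{12}$$
so the solution exists on $[0,\sigma]$. Itô's formula gives
$$\mathrm dG=-G\,\mathrm dX\,G,\qquad \mathrm d\operatorname{Tr}\log(X-Z)=\operatorname{Tr}(G\,\mathrm dX)+\tfrac N2\operatorname{Tr}_d(g\mathcal S[g])\,\mathrm dt.$$
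The last drift has imaginary part $N\operatorname{Tr}_d(\mathcal S[\operatorname{Im}g]\operatorname{Re}g)=-N\operatorname{Tr}_d(\dot Y\operatorname{Re}g)$. It therefore cancels in $\Lambda_t$. For $b\in \mathrm M_d$ we obtain
$$\begin{aligned}N\operatorname{Tr}_d(b\,\mathrm dg)&=-\operatorname{Tr}(GbG\,\mathrm dX),\\ \mathrm d\widehat Z&=-(1-t)\mathcal S[\mathrm dg],\\ \mathrm d\Lambda&=-\operatorname{Im}\operatorname{Tr}(G\,\mathrm dX)-N\operatorname{Re}\operatorname{Tr}_d(Y\,\mathrm dg).\end{aligned}\tag{13}$$

**Step 2: quadratic variations.** Put
$$q_t=\operatorname{Tr}_d\big(Y_t^{-1}\mathcal S[\operatorname{Im}g_t]\big)=-\frac{\mathrm d}{\mathrm dt}\log\det Y_t.$$
By (10) and (12),
$$\int_0^\sigma q_t\,\mathrm dt\le d\log(2/\delta)\le C\log N.\tag{14}$$
For $B\in \mathrm M_d\otimes \mathrm M_N$ define
$$|B|_t^2=\frac1N\sum_j\|Y_t^{1/2}BA_jY_t^{-1/2}\|_{\rm HS}^2.$$
The quadratic variation of $\int\operatorname{Tr}(B\,\mathrm dX)$ grows at rate $N^{-1}\sum_j\|(\operatorname{Tr}_d\otimes\mathrm{id})(BA_j)\|_{\rm HS}^2$. This partial trace is invariant under conjugation by $Y_t^{1/2}$, and it increases Hilbert–Schmidt norms by a factor at most $\sqrt d$. So the rate is at most $d\,|B|_t^2$.

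The identity $G^*YG=\operatorname{Im}G$ and the bound $\|Y^{1/2}GY^{1/2}\|\le1$ give
$$|G|_t^2=q_t,\qquad |GbG|_t^2\le\|Y^{-1/2}bY^{-1/2}\|^2\,q_t.\tag{15}$$
Let $b$ range over an orthonormal basis of the Hermitian $d\times d$ matrices, and consider the martingales
$$N\operatorname{Tr}_d\big(b(g_t-M)\big),\qquad N\delta\operatorname{Tr}_d\big(b(\widehat Z_t-i)\big),\qquad\Lambda_t-\Lambda_0.\tag{16}$$
In their differentials, $N\,\mathrm dg$ is paired with $b$, $\delta(1-t)\mathcal S[b]$ and $Y_t$ respectively. By (12), each of these three matrices lies between $-2Y_t$ and $2Y_t$. Hence, by (13)–(15), every martingale in (16) has quadratic variation at most $C\log N$ on $[0,\sigma]$.

**Step 3: conclusion.** By the exponential martingale inequality, outside an event of probability $Ce^{-c(N\delta)^2/\log N}$, all the processes (16) have modulus at most $N\delta/(4d)$ on $[0,\sigma]$. Then $\|g_\sigma-M\|\le\delta/4$ and $\|\widehat Z_\sigma-i\|\le1/4$, so $\sigma=1$. Thus
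$$\|Z_1-i\|\le\tfrac14,\qquad \operatorname{Im}g_1\le3\delta,\qquad|\Lambda(X,Z_1)-\Lambda(x,i)|\le N\delta.$$
Applying Lemma 5 to $(X,Z_1)$ and to $(x,i)$ proves (11).

**GOE matrices.** Each GOE index $j$ adds $N^{-1}A_jB^{\mathsf t}A_j\,\mathrm dt$ to the Itô rule, where $\mathsf t$ is transposition in the factor $\mathrm M_N$. The quadratic variation bounds at most double. Each term $\operatorname{Tr}(B\,\mathrm dX)$ in (13) acquires a drift of modulus at most
$$\frac1N\sum_j|\operatorname{Tr}(BA_jG^{\mathsf t}A_j)|\le|B|_t\,|G|_t.$$
Here we used Cauchy–Schwarz and the fact that $\mathsf t$ preserves Hilbert–Schmidt norms. By (14) and (15), the total drift of each process (16) is $O(\log N)$. So Step 3 still applies when $N\delta\ge C\log N$. ∎

## 3. Proof of Theorem 1

### 3.1 Linearization

We use the standard linearization of rational expressions [HT, HMS]. Consider an expression $R$ built from the $H_j$ and deterministic matrices by sums, products and inverses. Assume that all the inverses exist almost surely, and also exist when each $H_j$ is replaced by $s_j$.

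Then, in both models, $R=aL^{-1}b$. Here $a$ and $b$ are a scalar row and column, and $L$ is an invertible pencil, not necessarily Hermitian. Its size $m$ depends only on the length of the expression. To see this, represent an affine $f$, a product and an inverse by
$$\begin{pmatrix}1&0\end{pmatrix}\begin{pmatrix}1&-f\\0&1\end{pmatrix}^{-1}\begin{pmatrix}0\\1\end{pmatrix},\quad
\begin{pmatrix}a_1&0\end{pmatrix}\begin{pmatrix}L_1&-b_1a_2\\0&L_2\end{pmatrix}^{-1}\begin{pmatrix}0\\b_2\end{pmatrix},\quad
\begin{pmatrix}1&0\end{pmatrix}\begin{pmatrix}0&a\\b&-L\end{pmatrix}^{-1}\begin{pmatrix}1\\0\end{pmatrix},$$
and use direct sums for sums.

If $R$ is self-adjoint, write $R/2=aL^{-1}b$ and form the Hermitian pencil
$$\mathcal L=\begin{pmatrix}-E&a&b^*\\a^*&0&-L^*\\b&-L&0\end{pmatrix}.$$
Its lower right $2m\times 2m$ block is invertible and unitarily equivalent to its own negative. The Schur complement of this block is $R-E$. Hence, in both models,
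$$n_{\mathcal L}(0)=n_R(E)+mN.\tag{17}$$
By Theorem 4, **(1) holds for every such rational expression.**

### 3.2 Haar unitaries

We next compare Haar measure with the law of a rational expression of fixed length.

**Lemma 7.** *Let $N=2p\ge16$, and let $S_1,\dots,S_{16}$ be independent Haar conjugates of $S=\operatorname{diag}(I_p,-I_p)$. The product $S_1\cdots S_{16}$ has a density with respect to Haar measure on $\mathrm{SU}(N)$ that differs from $1$ by at most $2/N$ everywhere.*

*Proof.* We use the character method of [DS]. Note that $iS\in\mathrm{SU}(N)$ and $i^{16}=1$.

Index the irreducible characters $\chi$ by integers $l_1>\dots>l_N=0$. Then $\chi(1)=\Delta(l)/\Delta(l^0)$, where $\Delta$ is the absolute Vandermonde product and $l^0=(N-1,\dots,0)$.

Evaluate Weyl's formula at $(z_1,\dots,z_p,-z_1,\dots,-z_p)$, add and subtract the paired rows, and let $z_i\to1$. This gives Littlewood's factorization. Namely, $\chi(iS)=0$ unless $l$ consists of $p$ even numbers $e_i$ and $p$ odd numbers $o_j$, and in that case
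$$|\chi(iS)|=\frac{\Delta(e)\Delta(o)}{\Delta(e^0)\Delta(o^0)}.$$
By Cauchy's determinant formula,
$$\frac{|\chi(iS)|^2}{\chi(1)}=\frac{\mathcal C(l)}{\mathcal C(l^0)},\qquad \mathcal C(l)=\frac{\Delta(e)\Delta(o)}{\prod_{i,j}|e_i-o_j|}=\Big|\det\Big(\frac1{e_i-o_j}\Big)\Big|.$$
Convolution by $(1/(2j-1))_{j\in\mathbb Z}$ has norm $\pi/2$ on $\ell^2(\mathbb Z)$, since its symbol has constant modulus $\pi/2$. So $\mathcal C(l)\le(\pi/2)^p$.

Put $\omega_j=4j^2/(4j^2-1)$. Direct computation gives $\mathcal C(l^0)=\prod_{j<p}\omega_j^{p-j}$, and Wallis's formula says $\pi/2=\prod_{j\ge1}\omega_j$. Since $\log\omega_j\le1/(3j^2)$,
$$\frac{|\chi(iS)|^2}{\chi(1)}\le\prod_{j\ge1}\omega_j^{\min(j,p)}\le e^{(2+\log p)/3}\le 2p^{1/3}\le\sqrt N.$$
Nontrivial characters have $\chi(1)\ge N$, so $|\chi(iS)|/\chi(1)\le\chi(1)^{-1/4}$.

The nonconstant terms in the Fourier series of the law of the product are therefore uniformly bounded, in total, by
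$$\sum_{\chi\ne1}\chi(1)^2\Big|\frac{\chi(iS)}{\chi(1)}\Big|^{16}\le\sum_{\chi\ne1}\chi(1)^{-2}.$$
By [GLM], $\mathrm{SU}(N)$ has at most $j$ irreducible representations of dimension at most $j$. The last sum is thus at most $\sum_{j\ge1}\max(j,N)^{-2}\le2/N$. ∎

**Proof of (1) for even $N\ge16$.** Write $U_j=e^{i\theta_j}V_j$ with $V_j$ Haar on $\mathrm{SU}(N)$, and condition on the independent phases $\theta_j$. By Lemma 7, at the cost of a factor $2^k$ in probabilities, we may replace each $V_j$ by a product of sixteen independent reflections.

Each reflection is rational in Gaussian matrices. Let $e=\operatorname{diag}(I_p,0)$, and let $\Gamma=(H+iH')/\sqrt2$ be a Ginibre matrix made from two new GUE matrices. Then
$$2\,\Gamma e\,(e\Gamma^*\Gamma e+1-e)^{-1}e\Gamma^*-1\tag{18}$$
is a Haar conjugate of $S$.

In the free model, $\Gamma$ becomes a circular element $\gamma$. The inverse in (18) exists, because $e\gamma^*\gamma e$ has the Marchenko–Pastur law of ratio $1/2$ in the corner $e\mathcal Ae$. So (18) becomes a symmetry of trace zero.

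Multiplying each $\gamma$ on the left by a new free Haar unitary preserves the joint distribution, and conjugates the corresponding symmetry. Hence these symmetries are free from one another, from $\mathrm M_N$ and from the original $s_j$. A product of sixteen free traceless symmetries, times a phase, is a Haar unitary. The free counterpart of our rational expression thus has law $\mu_x$, and §3.1 gives (1).

**Other $N$.** Bounded $N$ is trivial. For odd $N$, define $X'$ of size $N+1$ by substituting into $P$ Haar unitaries, GUE matrices multiplied by $\sqrt{(N+1)/N}$, and the matrices $B_j\oplus0$.

We can couple each argument of $X'$ with the corresponding argument of $X$, padded by zero, so that they differ by rank at most $2$. For GUE matrices, take a corner. For unitaries, multiply $U\oplus1$ by a complex reflection sending the last basis vector to an independent uniform unit vector. Thus $\sup|n_X-n_{X'}|\le C$.

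The same construction between sizes $Nm$ and $(N+1)m$, with $B_j\otimes I_m$, gives ranks at most $2m$. Letting $m\to\infty$ in Voiculescu's theorem yields $\sup|n_x-n_{x'}|\le C$. So (1) for $X'$ implies (1) for $X$.

### 3.3 Proof of (2) and (3)

By Fatou's lemma, (1) also holds for left limits in $E$. Let $E_j=\inf\{E:n_x(E)\ge j\}$ for $1\le j\le N$. By monotonicity, $\sup|n_X-n_x|$ exceeds the maximum over the $2N$ points $E_j,E_j-$ by at most $1$. A union bound gives (2).

For (3), the GUE norm tail bound provides $R=R(k,K)$ such that $\|x\|\le R$ and $\mathbb E(\|X\|-R)_+\le C/N$. Now use $W_1=N^{-1}\int|n_X-n_x|\,\mathrm dE$, and integrate over $[-R,R]$ the bound $\mathbb E|n_X(E)-n_x(E)|\le C\sqrt{\log N}$ given by (1). ∎

## 4. Proof of Theorem 2

### 4.1 One Brownian motion

We run the argument of §2 on the cylinder. For a probability measure $\mu$ on $\mathbb R/2\pi\mathbb Z$ and $\zeta=\theta+iy$ with $y>0$, define
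$$\psi_\mu(\zeta)=\int\log(1-e^{i(\zeta-\phi)})\,\mathrm d\mu(\phi),\qquad g_\mu=\frac i2-\psi_\mu'=\frac12\int\cot\frac{\phi-\zeta}2\,\mathrm d\mu(\phi),$$
$$\Lambda_\mu(\zeta)=N\Big(\frac\theta2-\operatorname{Im}\psi_\mu-y\operatorname{Re}g_\mu\Big),\qquad n_\mu(\theta)=N\int\Big(\Big\lfloor\frac{\theta-\phi}{2\pi}\Big\rfloor+\frac12+\frac\phi{2\pi}\Big)\mathrm d\mu(\phi).$$
The increments of $n_\mu$ are $N$ times the masses of half-open arcs. With $u_j=(\phi+2\pi j-\theta)/y$, we have
$$\Lambda_\mu(\zeta)-\pi n_\mu(\theta_*)=N\int\sum_{j\in\mathbb Z}\big(h(u_j)-\pi1_{u_j\le(\theta_*-\theta)/y}\big)\,\mathrm d\mu(\phi).$$
It suffices to check this for $\theta_*=\theta$ and a point mass away from $\theta$. In that case both sides vanish as $y\downarrow0$, and both have $y$-derivative $Ny\operatorname{Im}g_\mu'$, by the partial fraction expansion of the cotangent.

The same expansion gives $y\operatorname{Im}g_\mu=\int\sum_j(1+u_j^2)^{-1}\mathrm d\mu$. So, by (6),
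$$|\Lambda_\mu(\zeta)-\pi n_\mu(\theta_*)|\le CNy\operatorname{Im}g_\mu(\zeta)\qquad\text{if }|\theta-\theta_*|\le y.\tag{19}$$

**Dynamics.** The Brownian motion solves $\mathrm dU=iU\,\mathrm dH-\frac12U\,\mathrm ds$. Put $w=e^{i\zeta}U_s^*$ and $R=w(1-w)^{-1}$. For $\mu=\mu_s^N$ and fixed $\zeta$, Itô's formula gives
$$N\,\mathrm d\psi=i\operatorname{Tr}(R\,\mathrm dH)-\tfrac N2\big(g^2+\tfrac14\big)\,\mathrm ds.$$
Along the characteristic $\dot\zeta_s=-g_s$, where $g_s=g_{\mu^N_s}(\zeta_s)$, the drift of $\psi$ becomes $\frac12(g-i/2)^2$. The drifts of $g$ and $\Lambda$ cancel, leaving
$$N\,\mathrm dg=\operatorname{Tr}\big(R(1+R)\,\mathrm dH\big),\qquad \mathrm d\Lambda=-\operatorname{Re}\operatorname{Tr}(R\,\mathrm dH)-Ny\operatorname{Re}\mathrm dg.\tag{20}$$
For $\mu=\nu_s$, the equation for $\psi$ holds without the noise term; this is Biane's moment equation [Bi]. Thus $g_{\nu_s}$ and $\Lambda_{\nu_s}$ are constant along their characteristics, which are straight lines.

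**Choice of scale.** Fix $t>0$, $\theta_*$ and $\delta\in[1/N,1]$. Since $\nu_t$ has no atoms, $y\operatorname{Im}g_{\nu_t}(\theta_*+iy)$ takes every positive value. Choose $\zeta_*=\theta_*+iy_*$ so that
$$y_*v=\delta,\qquad\text{where }m=g_{\nu_t}(\zeta_*),\quad v=\operatorname{Im}m.$$
Start the random characteristic at $\zeta_0=\zeta_*+tm$. Since $\mu_0^N=\nu_0$, we have $g_0=m$ and $\Lambda_0=\Lambda_{\nu_t}(\zeta_*)$.

Put $\widehat\zeta_s=\zeta_s-(t-s)g_s$, so that $\mathrm d\widehat\zeta=-(t-s)\,\mathrm dg$. Let $\sigma$ be the first time that $|g_s-m|=v/2$, or $|\widehat\zeta_s-\zeta_*|=y_*/2$, or $s=t$. Until then,
$$2y_s\ge y_*+(t-s)v.\tag{21}$$

**Quadratic variations.** Put $q_s=e^{-y_s}\operatorname{Im}g_s/y_s$. Then
$$\tau(R^*R)=\frac{e^{-y}\operatorname{Im}g}{\sinh y}\le q,\qquad y^2\tau(|R(1+R)|^2)\le\frac{y^2\,\tau(R^*R)}{(1-e^{-y})^2}\le Cq.$$
Moreover $v=\operatorname{Im}g_0\le\frac12\coth(y_0/2)$, so $\min(y_0,1)\,v\le3/2$. Since $y_\sigma\ge\delta/(2v)$,
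$$\int_0^\sigma q_s\,\mathrm ds=\int_{y_\sigma}^{y_0}\frac{e^{-y}}y\,\mathrm dy\le1+\log(3/\delta)\le C\log N.$$
By (20) and (21), the martingales $Ny_*(g_s-m)$, $Nv(\widehat\zeta_s-\zeta_*)$ and $\Lambda_s-\Lambda_0$ all have quadratic variation $O(\log N)$.

Outside an event of probability $Ce^{-c(N\delta)^2/\log N}$, they stay below $N\delta/4$ in modulus. Then $\sigma=t$, and (19) gives $|n_{\mu^N_t}(\theta_*)-n_{\nu_t}(\theta_*)|\le CN\delta$. Applying this at both endpoints of an arc proves the tail bound in (a). The $d_K$ and $W_1$ bounds follow as in §3.3.

**Paths.** Heat kernel concentration [MeM, §§2–3] shows that $W_1(\mu_t^N,\nu_t)$ exceeds its mean by $u$ with probability at most $2e^{-cN^2u^2/t}$. Take $u=C_{T,D}\sqrt{\log N}/N$, and use a union bound over a grid of mesh $N^{-3}$ in $[0,T]$. By the increment estimates of [MeM, §5], both measures move by $O(1/N)$ in $W_1$ between grid points, outside an exponentially small event. This proves (a).

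### 4.2 Several Brownian motions

**Lemma 8.** *Let $x$ and $x'$ be the values of $P$ at two families, each consisting of the $B_j$ and of semicircular and unitary elements that are free from one another and from $\mathrm M_N$. Suppose the families differ only in one unitary argument, whose laws are $\mu$ and $\mu'$. Then*
$$d_K(\mu_x,\mu_{x'})\le C_k\,d_K(\mu,\mu'),\qquad W_1(\mu_x,\mu_{x'})\le C_{k,K}\,W_1(\mu,\mu').$$

*Proof.* Suppose two Hermitian matrices have increasing eigenvalues $\lambda_i$ and $\lambda_i'$, and counting functions that differ by at most $\kappa$. Put $\lambda_i=+\infty$ beyond the last index. The sequences
$$\big(\min\{\max(\lambda_i,\lambda'_i),\lambda_{i+a}\}\big)_i,\qquad a=0,\dots,\kappa,$$
lead from $\lambda$ to $\max(\lambda,\lambda')$, and consecutive ones interlace. Each interlacing step is realized by a rank-one perturbation [HJ, §4.3]. The same holds starting from $\lambda'$. So, after unitary conjugation, the two matrices differ by rank at most $2\kappa$. A Cayley transform gives the same statement for unitary matrices and arcs.

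Apply this to unitary matrices of size $Nm$ whose spectral measures tend to $\mu$ and $\mu'$ in $d_K$. Conjugate both by the same Haar unitary. Substitute them in $P$, together with $B_j\otimes I_m$ and independent conjugation-invariant models of the other arguments. The two results differ by rank at most $C_kNm\,(d_K(\mu,\mu')+o(1))$. Letting $m\to\infty$ proves the first bound.

For the second, realize an optimal coupling of $\mu$ and $\mu'$ by commuting unitaries, free from the other arguments. Then $\tau|x-x'|\le C_{k,K}W_1(\mu,\mu')$. The element $x''=x+(x'-x)_+$ dominates both $x$ and $x'$, so
$$W_1(\mu_x,\mu_{x'})\le\tau(x''-x)+\tau(x''-x')=\tau|x-x'|.\qquad∎$$

To prove (b), write each Brownian argument in law as $V_jD_jV_j^*$, with $D_j$ diagonal and $V_j$ an independent Haar unitary. Apply Theorem 1 conditionally on the $D_j$. In the resulting free model, these arguments are free unitaries with laws $\mu_{D_j}$. Lemma 8 and part (a) allow us to replace those laws by $\nu_{t_j}$, within the errors stated in (2) and (3).

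For a word $w$, the number of eigenvalues in a closed arc is a value of the counting function of $-\operatorname{Re}(e^{-i\phi}w)$, for a suitable $\phi$. Open arcs are handled by taking complements. A union bound over the $O(N^2)$ arcs whose endpoints are quantiles of the free law finishes the proof. ∎

## 5. Proof of Theorem 3

We use Lindeberg replacement [TV, EY] in a self-improving form, in the spirit of [KY]. The point is that, at the balanced scale, the required derivative bounds hold for every pencil. Below, *overwhelming probability* means probability at least $1-N^{-D}$ for every $D$ and all large $N$. We write $\prec$ for bounds that hold with overwhelming probability, up to an arbitrarily small power of $N$.

By (17), Lemma 6 and §3.3, it suffices to consider a pencil
$$X=A_0\otimes I+\sum_jA_j\otimes W_j,\qquad A_0\in \mathrm M_d,$$
that satisfies (9) with $\delta=N^{-1+\varepsilon}$ and $\varepsilon<1/2$. We must show, uniformly over such pencils, that $|n_X(0)-n_x(0)|\le CN\delta$ with overwhelming probability.

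Now (7) reads $M=(A_0-i-\mathcal S[M])^{-1}$, so $\operatorname{Im}M=MY_0M^*=M^*Y_0M$. With (9) and (10), this gives
$$\|M\|\le\sqrt{2\delta},\qquad\|MA_j\|,\ \|A_jM\|\le\sqrt2,\qquad\|A_j\|\le\delta^{-1}.\tag{22}$$
Put $G=(X-i)^{-1}$, with $d\times d$ blocks $G_{ab}$, and $g=\langle G\rangle$. Define the vector
$$\Phi(X)=\big(N(g-M),\ \Lambda(X,i)-\Lambda(x,i)\big),$$
with its Euclidean norm. By Lemma 5, it suffices to prove $|\Phi|\le N^\varepsilon$ with overwhelming probability. Note that a perturbation of bounded rank changes $\Phi$ by $O(1)$, because $\|G\|\le1$ and $h$ is bounded and monotone.

**Step 1: the Gaussian case.** Suppose each $W_j$ is GUE or GOE. Put $f(Z)=\operatorname{Tr}\log(X-Z)-\operatorname{Tr}\log(x-Z)$.

By (4) and (5), both $\operatorname{Im}f(Z)$ and $\Lambda(X,Z)-\Lambda(x,Z)$ are integrals of the counting error of the pencil $\xi$ against measures of mass $\pi$. By Theorem 4, their $L^p$ norms are $O_p(\log N)$, uniformly in $Z$.

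For $\|b\|\le1$, the function $z\mapsto f(i+zb)$ is holomorphic on the unit disc, with derivative $-N\operatorname{Tr}_d(b(g-M))$ at $0$. This derivative is bounded by a constant times the average of $|\operatorname{Im}f|$ over $|z|=1/2$. Hence
$$\|\Phi\|_{L^p}=O_p(\log N)\qquad\text{for Gaussian }W_j.\tag{23}$$

**Step 2: resolvent entries.** For general Wigner matrices we claim that, with overwhelming probability,
$$|\Phi|\le N^{3\varepsilon/4}\quad\Longrightarrow\quad\max_{a,b}\|G_{ab}-1_{a=b}M\|\le\delta.\tag{24}$$
Let $G^{(a)}$ be the resolvent with block row and column $a$ removed, and let $g^{(a)}=N^{-1}\sum_{b\neq a}G^{(a)}_{bb}=g+O(1/N)$. Schur's formula gives $G_{aa}^{-1}=M^{-1}-\mathcal E$, where
$$\mathcal E=\sum_{j,l}A_j(Q_{jl}-1_{j=l}M)A_l-\sum_jA_jw^j_{aa},\qquad Q_{jl}=\sum_{b,c\ne a}w^j_{ab}G^{(a)}_{bc}w^l_{ca}.$$
The standard large deviation bounds for linear and quadratic forms [EY, Ch. 7] give
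$$\|Q_{jl}-1_{j=l}g^{(a)}\|\prec N^{-1}\|G^{(a)}\|_{\rm HS}=\big(N^{-1}\operatorname{Tr}_d\operatorname{Im}g^{(a)}\big)^{1/2}.$$
If $|\Phi|\le N^{3\varepsilon/4}$, the right side is $O(\delta N^{-\varepsilon/2})$, and so $Q_{jl}-1_{j=l}M=o(\delta)$. Also $w^j_{aa}=o(\sqrt\delta)$ with overwhelming probability. By (22), $M\mathcal E=o(1)$ and $M\mathcal EM=o(\delta)$. Therefore
$$G_{aa}-M=(1-M\mathcal E)^{-1}M\mathcal EM=o(\delta).$$
The same argument applies to $G^{(a)}_{bb}$. For $a\ne b$, use
$$G_{ab}=-\sum_jG_{aa}A_j\sum_{c\ne a}w^j_{ac}G^{(a)}_{cb}.$$
Here $G_{aa}A_j=O(1)$, and the inner sum is $\prec(N^{-1}\operatorname{Tr}_d\operatorname{Im}G^{(a)}_{bb})^{1/2}=O(\delta N^{-\varepsilon/2})$. This proves (24).

**Step 3: derivatives.** Call $X'$ a *neighbor* of $X$ if it is obtained by multiplying at most two of the independent entries by numbers in $[0,1]$. Suppose that the conclusion of (24) holds, and that all entries have modulus at most $N^{-1/2+\varepsilon/20}$.

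By (22), $G_{ab}=O(\sqrt\delta)$ and $G_{ab}A_j=O(1)$. The resolvent expansion then gives $\|G'_{ab}-1_{a=b}M\|\le2\delta$ for every neighbor. Consequently $A_jG'_{ab}=O(1)$. For $B\in\mathrm M_d$ with $\|B\|\le1$, we also have
$$\|A_j(G'BG')_{ab}\|\le\delta^{-1}\|\operatorname{Im}G'_{aa}\|^{1/2}\|\operatorname{Im}G'_{bb}\|^{1/2}\le4.$$
Every derivative of $\Phi$ in the real and imaginary parts of the entries is built from a bounded number of traces of products of these two kinds of factors. So all derivatives of orders $1$ to $6$ are $O(1)$ at every neighbor. Without any assumption, they are bounded by a fixed power of $N$.

Put $\rho=N^{\varepsilon/2}$. Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Define
$$F_m=\chi(|\Phi|/\rho-2m),\qquad p_m=\sup\mathbb EF_m.$$
The supremum is over all Wigner tuples with the given symmetry types and moment bounds. We enlarge those bounds so that Gaussian entries satisfy them.

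Fix $m\ge1$. If a derivative of $F_m$ is nonzero at a neighbor of $X$, then $(2m-1)\rho\le|\Phi(X)|\le(2m+2)\rho$. In that case $F_{m-1}(X)=1$, and the hypothesis of (24) holds.

Let $\Gamma$ be the largest modulus of a derivative of $F_m$ of order $1$ to $6$ at a neighbor of $X$. We have shown that $\Gamma\le C\rho^{-1}F_{m-1}(X)$ with overwhelming probability. Thus, for every entry $w$, every $n\le4$, every $D$ and large $N$,
$$\mathbb E\big[|w|^n\Gamma\big]\le N^{-n/2}\beta,\qquad\beta:=N^{-\varepsilon/4}p_{m-1}+N^{-D}.\tag{25}$$

**Step 4: replacement.** Replace the entries by Gaussian ones, one at a time. At each step, Taylor expand $F_m$ about the matrix $X^0$ in which the current entry is zero.

By (25), a diagonal entry changes $\mathbb EF_m$ by $O(\beta/N)$. For an off-diagonal entry $w^j_{ab}$, the terms of order at most two agree, and the fourth-order remainder is $O(\beta/N^2)$. The third-order terms are $O(N^{-3/2})\,|\mathbb ET(X^0)|$, where $T$ is a third derivative of $F_m$ in that entry.

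To bound $\mathbb ET(X^0)$, replace all other off-diagonal entries of row $a$, in every $W_l$, by Gaussian ones. There are at most $kN$ of them. By a second-order Taylor expansion and (25), each replacement changes $\mathbb ET(X^0)$ by $O(N^{-3/2}\beta)$.

After these replacements, the law of $X^0$ is invariant under changing the sign of row and column $a$. This operation preserves $F_m$ and changes the sign of $T$, so the expectation is now zero. Hence the original $\mathbb ET(X^0)$ is $O(N^{-1/2}\beta)$, and each off-diagonal entry contributes $O(\beta/N^2)$ in total.

Summing over all entries and using (23), we obtain
$$p_m\le C\big(N^{-\varepsilon/4}p_{m-1}+N^{-D}\big).$$
Since $p_0\le1$, we get $p_m\le CN^{-D}$ for some $m=m(\varepsilon,D)$. Thus $|\Phi|\le(2m+1)\rho\le N^\varepsilon$ outside an event of probability $CN^{-D}$. As $D$ and $\varepsilon$ are arbitrary, Theorem 3 follows. ∎
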